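\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\vf}{\varphi}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Saddle connections in arbitrary Borel sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the metric theorems of the geometry of numbers to translation surfaces. For any ergodic $\SL_2(\R)$-invariant probability measure on a stratum and any Borel set in the plane, almost every surface has finitely or infinitely many saddle connections with holonomy in the set, according as its area is finite or infinite. In the second case the count has the expected asymptotics, with a power saving. We also show that a set of area $V$ is missed with probability $O(V^{-1+\eps})$, however small the spectral gap may be. Applications include a Khintchine theorem without monotonicity, an almost sure expansion of the number of saddle connections of length at most $R$ with error $O(R^{1+\eps})$, and a shrinking target theorem for the Teichm\"uller horocycle flow.
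\end{abstract}

\maketitle

\section{Introduction}
Let $A\subseteq\R^n$ be a Borel set and let $\Lambda$ be a random unimodular lattice. By Siegel's formula, the expected number of nonzero points of $\Lambda$ in $A$ is the volume of $A$, so a set of finite volume almost surely contains finitely many of them. The converse is a statement of Borel--Cantelli type and requires a second moment. Rogers \cite{Rog55} proved it for $n\geq3$, and Schmidt \cite{Sch60} obtained an asymptotic formula for all $n\geq 2$ (in the plane, with the covolume also random). For unimodular lattices in the plane the variance is controlled by Eisenstein series \cite{Ran70}. From these variance bounds Athreya and Margulis \cite{AM09} deduced their random Minkowski theorem: a set of volume $V$ is missed with probability $O(1/V)$. None of these results assumes anything about the shape of $A$.

The holonomy vectors of the saddle connections on a translation surface generalize the primitive vectors of a planar lattice, and the same questions can be asked about them. The analogue of Siegel's formula is due to Veech \cite{Vee98}. The almost sure results that followed concern sets of special shape. Eskin and Masur \cite{EM01} proved quadratic asymptotics for discs, and Nevo, R\"uhr and Weiss \cite{NRW20} obtained a power saving for discs, sectors and ellipses. Marchese \cite{Mar12} proved a Khintchine theorem for regions bounded by a graph, under a monotonicity condition. Athreya, Cheung and Masur \cite{ACM19} showed that the second moment is finite for bounded sets, but their argument does not bound it in terms of the area. To our knowledge, arbitrary sets have been treated only on closed $\SL_2(\R)$-orbits, where the space is homogeneous and Eisenstein series are again available (see Burrin and Fairchild \cite{BF22}).

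Here we solve the problem for all Borel sets and all ergodic invariant measures. The guiding idea comes from Kelmer's work on shrinking targets in hyperbolic manifolds \cite{Kel17}, which builds on \cite{GK17}. Instead of estimating an average by the spectral gap, he splits off the exceptional eigenfunctions. The rest has square root cancellation, and the slow decay of each exceptional eigenfunction is compensated by the fact that it lies in $L^p$ for a correspondingly large $p$. In \cite{Kel17} this integrability is read from the Fourier expansion at the cusps. On a stratum we have neither such expansions nor a theory of Eisenstein series, so both halves of the argument need new proofs.

\subsection{The general setup}
Let $G=\SL_2(\R)$ and $K=\SO(2)$. Let $\cH$ be a stratum of translation surfaces of area one, and fix an ergodic $G$-invariant probability measure $\mu$ on $\cH$, for example the Masur--Veech measure on a connected component. For $x\in\cH$ let $\Lambda_x\subseteq\R^2\setminus\{0\}$ be the multiset of holonomy vectors of its oriented saddle connections. For a Borel set $A\subseteq\R^2$ we write $|A|$ for its area and
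$$N_A(x)=\#(\Lambda_x\cap A).$$
The mean of $N_A$ is $c|A|$, where $c>0$ is the Siegel--Veech constant of $\mu$.

A function or a subset of $\cH$ is called \emph{spherical} if it is $K$-invariant. The hyperbolic Laplacian acts on spherical functions along the $G$-orbits. By a theorem of Avila and Gou\"ezel (see Section \ref{s:decomp}), its spectrum in $(0,\frac14)$ is a sequence of \emph{exceptional} eigenvalues $(1-\sigma_j^2)/4$, listed with multiplicity, where
$$1>\sigma_1\geq\sigma_2\geq\cdots>0.$$
The sequence $\sigma_j$ is finite or tends to zero. If it is empty we put $\sigma_1=0$.

We write $X\ll Y$ or $X=O(Y)$ if $|X|\leq CY$ for a constant $C$, and $X\asymp Y$ if $X\ll Y\ll X$. Constants may depend on $\mu$ and on the parameters shown as subscripts.

\subsection{A Borel--Cantelli theorem}
Our first result is the analogue of the theorems of Rogers and Schmidt.

\begin{thm}\label{t:BC}
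Let $A\subseteq\R^2$ be a Borel set. If $|A|<\infty$ then $\Lambda_x\cap A$ is finite for a.e.\ $x$, and if $|A|=\infty$ then it is infinite for a.e.\ $x$. Moreover, let $\{A_t\}_{t>0}$ be an increasing family of Borel sets of finite area with $|A_t|\to\infty$. Then for a.e.\ $x$, as $t\to\infty$,
$$N_{A_t}(x)=c|A_t|+O\big(|A_t|^{\frac{1+\sigma_1}{2}}\log^2|A_t|\big).$$
\end{thm}

It follows from a variance bound that depends only on the area.

\begin{thm}\label{t:var}
Uniformly over all Borel sets $A\subseteq\R^2$ of finite area,
$$\int_\cH\big(N_A-c|A|\big)^2d\mu\ll|A|+|A|^{1+\sigma_1}.$$
\end{thm}

\begin{rem}
Each exceptional eigenfunction enters with a coefficient $b_j$ (see Proposition \ref{p:exc}), and $\sigma_1$ may be replaced by the largest $\sigma_j$ with $b_j\neq0$. With this change the bound is attained by large discs. If all the $b_j$ vanish, the variance is $O(|A|)$, as it is for primitive lattice vectors.
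\end{rem}

Applying Theorem \ref{t:BC} to the region between two graphs gives a Khintchine theorem with a count of the solutions. It needs no monotonicity and allows a moving target.

\begin{cor}
Let $\psi:[1,\infty)\to[0,1]$ and $\xi:[1,\infty)\to\R$ be Borel functions. For a.e.\ $x$, the number of $(v_1,v_2)\in\Lambda_x$ with
$$1\leq v_2\leq T,\qquad|v_1-\xi(v_2)|<\psi(v_2)$$
stays bounded as $T\to\infty$ if $\int_1^\infty\psi<\infty$, and is asymptotic to $2c\int_1^T\psi$ otherwise.
\end{cor}

\subsection{A random Minkowski theorem}
By Theorem \ref{t:var} and Chebyshev's inequality, a set $A$ of large area is missed with probability $O(|A|^{\sigma_1-1})$. This is weak when the spectral gap is small. Treating the exceptional spectrum separately removes the gap from the exponent.

\begin{thm}\label{t:mink}
Let $\eps,\delta>0$. For every Borel set $A\subseteq\R^2$ with $1\leq|A|<\infty$,
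$$\mu\big\{x:\big|N_A(x)-c|A|\big|\geq\delta|A|\big\}\ll_{\eps,\delta}|A|^{-1+\eps}.$$
In particular, $\mu\{x:\Lambda_x\cap A=\emptyset\}\ll_\eps|A|^{-1+\eps}$.
\end{thm}

\begin{rem}
The exponent $-1$ cannot be improved in this generality. Suppose $\mu$ is supported on a closed orbit, and let $x_0$ be a horizontally periodic surface in it. The horizontal vectors of $\Lambda_{x_0}$ have length at most some $L$, and the others have vertical component of size at least some $h>0$. In the notation of Section \ref{s:coord}, the surfaces $k_\theta a_ru_tx_0$ with $r\leq\min(1/L,h/R)$ miss the annulus $1<|v|<R$. They form a cusp neighborhood of measure $\asymp R^{-2}$. We do not know whether the $\eps$ can always be removed. By Theorem \ref{t:var} it can when $\sigma_1=0$.
\end{rem}

The easy half of the Borel--Cantelli lemma now gives a criterion for a sequence of targets to be eventually always hit. The targets need not be related to one another.

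\begin{cor}
Let $A_m\subseteq\R^2$ be Borel sets of finite area with $\sum_m|A_m|^{-1+\eps}<\infty$ for some $\eps\in(0,1)$. Then $N_{A_m}(x)\sim c|A_m|$ for a.e.\ $x$.
\end{cor}

\subsection{Counting in dilates}
For the dilates of a fixed set the exceptional spectrum contributes secondary main terms, and the remainder has square root size.

\begin{thm}\label{t:dilate}
Let $\Omega\subseteq\R^2$ be a Borel set of finite positive area, star-shaped about the origin. There are functions $\psi_j\in L^2(\mu)$ such that for every $\eps>0$ and a.e.\ $x$, as $R\to\infty$,
$$N_{R\Omega}(x)=c|\Omega|R^2+\sum_{\sigma_j\geq\eps}\psi_j(x)R^{1+\sigma_j}+O(R^{1+\eps}).$$
\end{thm}

Already for the disc, this sharpens the error term $O(R^{2-\kappa})$, with a small $\kappa>0$, of \cite{NRW20}.

\subsection{Shrinking targets for the horocycle flow}
Along the way we show that the $j$th exceptional eigenfunction lies in $L^p(\mu)$ for all $p<2/(1-\sigma_j)$. This is the same range as for a residual form on a hyperbolic surface. Kelmer's argument then carries over to the horocycle flow $u_t=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ on $\cH$.

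\begin{thm}\label{t:horo}
Let $B_1\supseteq B_2\supseteq\cdots$ be measurable spherical subsets of $\cH$ with $\mu(B_m)\asymp m^{-\eta}$, where $0<\eta<1$. Then for a.e.\ $x$ and all sufficiently large $m$,
$$\#\{1\leq k\leq m:u_kx\in B_m\}\asymp m^{1-\eta}.$$
\end{thm}

In particular, the targets may be preimages of arbitrary Borel subsets of the moduli space of Riemann surfaces.

\section{Preliminaries}

\subsection{Coordinates}\label{s:coord}
Let $k_\theta\in K$ be the rotation by $\theta$, let $a_r=\operatorname{diag}(r,r^{-1})$, and let $e_\theta=(\cos\theta,\sin\theta)$. We write $\|g\|$ for the operator norm and $D_r$ for the closed disc of radius $r$ about the origin. For $v=re_\theta$ with $r>0$ put $g_v=k_\theta a_r$, so that $g_ve_0=v$. Since $\det(w,v)=\det(e_0,g_w^{-1}g_ve_0)$, we have
\begin{equation}\label{e:det}
\|g_w^{-1}g_v\|\geq|\det(w,v)|.
\end{equation}
The group acts on functions on $\R^2$ and on $\cH$ by $(g\cdot f)(y)=f(g^{-1}y)$. A \emph{test function} is an element of $C_c^\infty(\R^2\setminus\{0\})$.

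\subsection{The Siegel--Veech transform}
For a function $f$ on $\R^2$ let $\widehat f(x)=\sum_{v\in\Lambda_x}f(v)$, so that $N_A=\widehat{\chi_A}$. Since $\Lambda_{gx}=g\Lambda_x$ and $\Lambda_x=-\Lambda_x$, the map $f\mapsto\widehat f$ commutes with $G$, and $\widehat f$ is fixed by $-I$. We use two known facts. The first is the Siegel--Veech formula \cite{Vee98,EM01}: for every Borel function $f\geq0$,
\begin{equation}\label{e:SV}
\int_\cH\widehat f\,d\mu=c\int_{\R^2}f(v)\,dv.
\end{equation}
The second is that there is an exponent $q>2$ such that
\begin{equation}\label{e:Lq}
N_A\in L^q(\mu)\quad\text{for every bounded Borel set }A.
\end{equation}
For the Masur--Veech measures see \cite{ACM19,AFM23}. The general case is due to Bonnafoux \cite{Bon22}.

By \eqref{e:Lq}, on functions supported in a fixed compact set the transform is continuous from the supremum norm to $L^2(\mu)$. It therefore sends test functions to smooth vectors, and commutes with the action of the Lie algebra on them.

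\subsection{Spectral theory}
For the representation theory of $G$ we refer to \cite{Kna86}. Let $\cC$ be the Casimir operator, scaled and shifted so that it acts on functions on $\R^2\setminus\{0\}$ as $(r\partial_r+1)^2$. The nontrivial irreducible unitary representations on which $-I$ acts trivially are of three kinds:
\begin{itemize}
\item the spherical principal series, on which $\cC=s^2$ with $s\in i\R$;
\item the complementary series, on which $\cC=\sigma^2$ with $0<\sigma<1$;
\item the discrete series, generated by a vector of lowest weight $k$ or highest weight $-k$, with $k\geq2$ even.
\end{itemize}

We need a model $\cV_\sigma$ for the complementary series. Consider smooth even functions $h$ on $\R^2\setminus\{0\}$ that are homogeneous of degree $-1-\sigma$. We identify $h$ with the function $h(e_\theta)=\sum_nh_ne^{2in\theta}$ on $\R/\pi\Z$, which we equip with its Haar probability measure. Then $\cV_\sigma$ is the completion in the $G$-invariant norm
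\begin{equation}\label{e:norm}
\|h\|_{\cV_\sigma}^2=\gamma_\sigma\int_0^\pi\!\!\int_0^\pi\frac{h(e_\theta)\overline{h(e_{\theta'})}}{|\sin(\theta-\theta')|^{1-\sigma}}\,d\theta\,d\theta'=\sum_{n\in\Z}\omega_n|h_n|^2.
\end{equation}
Here $\gamma_\sigma$ is chosen so that the spherical vector $h^\circ(v)=|v|^{-1-\sigma}$ has norm one, and
$$\omega_n=\prod_{0\leq l<|n|}\frac{2l+1-\sigma}{2l+1+\sigma}\ll_\sigma(1+|n|)^{-\sigma}.$$
The sharp Hardy--Littlewood--Sobolev inequality on the circle \cite{Lie83,Bec93} states that
\begin{equation}\label{e:HLS}
\|h\|_{\cV_\sigma}\leq\|h\|_{L^{2/(1+\sigma)}(\R/\pi\Z)}.
\end{equation}

The Mellin transform $M_\sigma f(v)=\int_\R f(tv)|t|^\sigma dt$ is a $G$-equivariant map from test functions to $\cV_\sigma$. Its Fourier coefficients are
\begin{equation}\label{e:Mn}
(M_\sigma f)_n=\frac1\pi\int_{\R^2}f(v)\,r^{\sigma-1}e^{-2in\theta}\,dv\qquad(v=re_\theta).
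\end{equation}

\begin{lem}\label{l:mellin}
For $0<\sigma<1$ and any Borel set $A$ of finite area,
$$\|M_\sigma\chi_A\|_{\cV_\sigma}\leq2|A|^{\frac{1+\sigma}2}\qquad\text{and}\qquad\int_A\int_A|\det(w,v)|^{\sigma-1}\,dv\,dw\ll_\sigma|A|^{1+\sigma}.$$
\end{lem}
\begin{proof}
Let $m(\theta)=\int_\R\chi_A(te_\theta)|t|\,dt$, so that $\int_0^\pi m(\theta)\,d\theta=|A|$. The function $|t|^{\sigma-1}$ decreases with $|t|$. Hence, among subsets of $\R$ of mass $m$ for the measure $|t|\,dt$, the interval $[-\sqrt m,\sqrt m]$ has the largest mass for $|t|^\sigma dt$. Thus $M_\sigma\chi_A(e_\theta)\leq2m(\theta)^{(1+\sigma)/2}$, and \eqref{e:HLS} gives the first bound. In polar coordinates the double integral equals $\gamma_\sigma^{-1}\|M_\sigma\chi_A\|^2_{\cV_\sigma}$, which gives the second.
\end{proof}

\subsection{Spectral decomposition}\label{s:decomp}
By Eskin and Mirzakhani \cite{EM18} the measure $\mu$ is affine. For such measures Avila and Gou\"ezel \cite{AG13} proved that, for every $\delta>0$, the spectrum of the Laplacian in $(0,\frac14-\delta)$ consists of finitely many eigenvalues of finite multiplicity. The subspace of $L^2(\mu)$ fixed by $-I$ is therefore an orthogonal sum of $G$-invariant subspaces
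\begin{equation}\label{e:decomp}
\C\oplus V_0\oplus V_{\rm disc}\oplus\bigoplus_{j\geq1}V_j.
\end{equation}
Here $V_0$ is a direct integral of spherical principal series, $V_{\rm disc}$ is a direct sum of discrete series, and $V_j\cong\cV_{\sigma_j}$. Let $P_j$, for $j\geq0$, be the orthogonal projection to $V_j$. For $j\geq1$ we identify $V_j$ with $\cV_{\sigma_j}$, and let $\vf_j\in V_j$ be the exceptional eigenfunction corresponding to $h^\circ$.

For $0<\eps<1$ let $\cR_\eps$ be the space of spherical functions in $L^2(\mu)$ that are orthogonal to the constants and to the finitely many $\vf_j$ with $\sigma_j\geq\eps$.

\subsection{Decay of matrix coefficients}
We need the asymptotics of $a_r\cdot h^\circ$, uniformly in the $K$-type.

\begin{lem}\label{l:pn}
Let $0<\sigma<1$ and $\kappa_\sigma=\int_\R(1+y^2)^{-(1+\sigma)/2}dy$. For $r\geq1$, the $n$th Fourier coefficient $p_n(r)$ of $a_r\cdot h^\circ\in\cV_\sigma$ satisfies
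$$p_n(r)=\frac{r^{\sigma-1}}\pi\left(\kappa_\sigma+O_\sigma\Big(\min\Big\{1,\frac{1+|n|}{r^2}\Big\}^\sigma\Big)\right).$$
\end{lem}
\begin{proof}
The substitution $y=r^2\tan\theta$ gives
\begin{align*}
p_n(r)&=\frac1\pi\int_{-\pi/2}^{\pi/2}\frac{\cos(2n\theta)\,d\theta}{(r^{-2}\cos^2\theta+r^2\sin^2\theta)^{(1+\sigma)/2}}\\
&=\frac{r^{\sigma-1}}\pi\int_\R\frac{(\cos\theta)^{1-\sigma}\cos(2n\theta)}{(1+y^2)^{(1+\sigma)/2}}\,dy.
\end{align*}
Put $\tau=(1+|n|)/r^2$. Since $|\theta|\leq|y|/r^2$, the last numerator is $1+O(\min\{1,\tau|y|\})$. The integral of $\min\{1,\tau|y|\}(1+y^2)^{-(1+\sigma)/2}$ over $\R$ is $O_\sigma(\min\{1,\tau\}^\sigma)$.
\end{proof}

Let $\cA_r\psi=\int_K(ka_r)\cdot\psi\,dk$. This operator multiplies the spherical vector of the representation with parameter $s$ by
$$\Phi_s(r)=\frac1\pi\int_0^\pi|a_r^{-1}e_\theta|^{-1-s}\,d\theta.$$
For $0<\sigma<1$ the function $\Phi_\sigma=p_0$ is positive and continuous, so Lemma \ref{l:pn} gives $\Phi_\sigma(r)\asymp_\sigma r^{\sigma-1}$ for $r\geq1$. For real $s$ the value $\Phi_s(r)$ is even and convex in $s$, so $|\Phi_s|\leq\Phi_{\operatorname{Re}s}\leq\Phi_\eps$ when $0\leq\operatorname{Re}s\leq\eps$. Hence
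\begin{equation}\label{e:Ar}
\|\cA_r\psi\|_2\ll_\eps r^{\eps-1}\|\psi\|_2\qquad(\psi\in\cR_\eps,\ r\geq1).
\end{equation}
For spherical $\psi$ we have $\langle g\cdot\psi,\psi\rangle=\langle\cA_{\|g\|}\psi,\psi\rangle$. Thus, for $\psi\in\cR_\eps$ and $j\geq1$,
\begin{equation}\label{e:decay}
|\langle g\cdot\psi,\psi\rangle|\ll_\eps\|g\|^{\eps-1}\|\psi\|_2^2,\qquad|\langle g\cdot\vf_j,\vf_j\rangle|\ll_j\|g\|^{\sigma_j-1}.
\end{equation}

\section{Mean square estimates}
We now estimate the components of $\widehat f$ in \eqref{e:decomp}. We first show that the transform is bounded on $L^2$ near the origin. The Casimir operator then carries this information to the whole plane.

\subsection{Short saddle connections}
\begin{prop}\label{p:short}
For every Borel function $f$ supported in $D_1$ we have $\|\widehat f\|_2\ll\|f\|_2$.
\end{prop}
\begin{proof}
Write $N_r$ for $N_{D_r}$, and let $q$ be as in \eqref{e:Lq}. We claim that
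\begin{equation}\label{e:small}
\int N_r^q\,d\mu\ll r^2\qquad(0<r\leq2).
\end{equation}
Consider triangles with a vertex at the origin. Any two of the same area differ by an element of $G$, so their counting functions have the same distribution. A fixed triangle $\Delta$ of area $4$ contains at least $2/r^2$ triangles $\Delta_i$ of area $r^2$ with disjoint interiors. By \eqref{e:SV} their boundaries almost surely miss $\Lambda_x$, so $\sum_iN_{\Delta_i}^q\leq N_\Delta^q$ a.e. It follows from \eqref{e:Lq} that $\int N_{\Delta_i}^q\,d\mu\ll r^2$. Four triangles of area $r^2$ cover $D_r$, which proves \eqref{e:small}.

Let $q'<2$ be the conjugate exponent and put $\alpha=1-2/q>0$. Since $N_r$ is integer valued, \eqref{e:small} also holds with $q'$ in place of $q$. H\"older's inequality gives
\begin{equation}\label{e:cross}
\int N_sN_r\,d\mu\ll s^{2/q'}r^{2/q}=sr(s/r)^\alpha\qquad(0<s\leq r\leq2).
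\end{equation}

Now let $r,s\leq1$, and let $f,h\geq0$ be supported in $D_r\setminus D_{r/2}$ and $D_s\setminus D_{s/2}$ respectively. If $\|g\|\leq2$ then $gD_s\subseteq D_{2s}$, so the invariance of $\mu$ gives
$$\int\widehat{f^2}\,N_s\,d\mu\leq\int\widehat{g\cdot f^2}\,N_{2s}\,d\mu.$$
We average this over $\|g\|\leq2$. The image of the Haar measure on this set under the submersion $g\mapsto g^{-1}v$ has density $O(|v|^{-2})$. Also $f(g^{-1}v)$ vanishes unless $r/4\leq|v|\leq2r$. The average of $g\cdot f^2$ is therefore $\ll r^{-2}\|f\|_2^2\,\chi_{D_{2r}}$, and
$$\int\widehat{f^2}\,N_s\,d\mu\ll r^{-2}\|f\|_2^2\int N_{2r}N_{2s}\,d\mu.$$
The same holds with $(f,r)$ and $(h,s)$ interchanged. By Cauchy--Schwarz we have the pointwise bound $\widehat f\,\widehat h\leq(\widehat{f^2}N_s)^{1/2}(\widehat{h^2}N_r)^{1/2}$. Integrating, and using Cauchy--Schwarz again together with \eqref{e:cross}, we get
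$$\int\widehat f\,\widehat h\,d\mu\ll(s/r)^\alpha\|f\|_2\|h\|_2\qquad(s\leq r).$$

For general $f$ supported in $D_1$, let $f_l$ be the restriction of $|f|$ to $D_{2^{-l}}\setminus D_{2^{-l-1}}$. Then
\[
\|\widehat f\|_2^2\ll\sum_{l,l'\geq0}2^{-\alpha|l-l'|}\|f_l\|_2\|f_{l'}\|_2\ll\|f\|_2^2.\qedhere
\]
\end{proof}

For $\psi\in L^2(\mu)$ define a distribution $\psi^*$ on $\R^2\setminus\{0\}$ by $\langle\psi^*,f\rangle=\langle\psi,\widehat f\rangle$. It plays the role of the constant term of an automorphic form. The map $\psi\mapsto\psi^*$ is continuous and $G$-equivariant. By Proposition \ref{p:short},
\begin{equation}\label{e:star}
\psi^*\text{ is square integrable on }\{0<|v|<1\}.
\end{equation}

\subsection{The tempered spectrum}
Dilations of the plane do not act on $\cH$. However, the transforms of the dilates of $f$ solve a wave equation, which lets us trade large vectors for small ones. This use of the wave equation is modelled on the scattering theory of Lax and Phillips \cite{LP76}.

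\begin{prop}\label{p:temp}
For every test function $f$ we have $\|P_0\widehat f\|_2\ll\|f\|_2$, and $\widehat f$ is orthogonal to $V_{\rm disc}$.
\end{prop}
\begin{proof}
For $t\in\R$ let $f_t(v)=e^tf(e^tv)$. Then $\|f_t\|_2=\|f\|_2$ and $\partial_tf_t=(r\partial_r+1)f_t$, so $\partial_t^2f_t=\cC f_t$. Hence $F(t)=P_0\widehat{f_t}$ is a smooth curve in $V_0$, consisting of smooth vectors, and $F''=\cC F$.

On $V_0$ the closure of $\cC$ is self-adjoint and nonpositive, so we can write it as $-T^2$ with $T\geq0$. Then
$$F(0)+F(2t)=2\cos(tT)F(t).$$
Indeed, after applying the spectral projection of $T$ to a bounded interval, this is the usual identity for solutions of $F''=-T^2F$ with $T$ bounded. When $t$ is large, both $f_t$ and $f_{2t}$ are supported in $D_1$. Proposition \ref{p:short} then gives
$$\|P_0\widehat f\|_2\leq2\|\widehat{f_t}\|_2+\|\widehat{f_{2t}}\|_2\ll\|f\|_2.$$

Next let $\psi\in V_{\rm disc}$ be a lowest weight vector, of weight $k\geq2$. In the coordinate $z=re^{i\theta}$, with the convention that $e^{ik\theta}$ has weight $k$, the lowering operator acts on the plane as a multiple of $\bar z\,\partial_z$. So $\psi^*$ is antiholomorphic of weight $k$, that is, a multiple of $\bar z^{-k}$. By \eqref{e:star} it vanishes. Highest weight vectors are treated in the same way, with $z^{-k}$. The $G$-translates of all these vectors span a dense subspace of $V_{\rm disc}$, so $\psi^*=0$ for every $\psi\in V_{\rm disc}$.
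\end{proof}

\subsection{The exceptional spectrum}
\begin{prop}\label{p:exc}
There are constants $b_j$ with $\sum_j|b_j|^2<\infty$ such that
$$P_j\widehat f=b_jM_{\sigma_j}f$$
for every $j\geq1$ and every test function $f$.
\end{prop}
\begin{proof}
Write $\sigma=\sigma_j$. The distribution $\vf_j^*$ is radial and satisfies $(r\partial_r+1)^2\vf_j^*=\sigma^2\vf_j^*$. It is thus a linear combination of $r^{\sigma-1}$ and $r^{-\sigma-1}$, and \eqref{e:star} excludes the second function. By \eqref{e:Mn} with $n=0$, there is a constant $b_j$ such that
$$\langle\widehat f,\vf_j\rangle=\frac{b_j}\pi\int f(v)|v|^{\sigma-1}dv=b_j\langle M_\sigma f,h^\circ\rangle$$
for all test functions $f$. Replacing $f$ by $g^{-1}\cdot f$ shows that $P_j\widehat f-b_jM_\sigma f$ is orthogonal to $g\cdot\vf_j$ for all $g\in G$. Since $V_j$ is irreducible, this difference is zero.

Finally, fix a nonzero test function $f\geq0$. The integrals $\int f(v)|v|^{\sigma_j-1}dv$ are bounded below uniformly in $j$, so Bessel's inequality gives $\sum_j|b_j|^2\ll\|\widehat f\|_2^2$.
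\end{proof}

We now pass from test functions to arbitrary sets.

\begin{prop}\label{p:sets}
For every Borel set $A$ of finite area, $N_A\in L^2(\mu)$ and
$$N_A=c|A|+P_0N_A+\sum_{j\geq1}P_jN_A.$$
We have $\|P_0N_A\|_2^2\ll|A|$, and for $j\geq1$ and $R>0$,
\begin{equation}\label{e:Pj}
\|P_jN_A\|_2^2\leq4|b_j|^2|A|^{1+\sigma_j},\qquad P_jN_{RA}=R^{1+\sigma_j}P_jN_A.
\end{equation}
If $A$ is relatively compact in $\R^2\setminus\{0\}$, then also $P_jN_A=b_jM_{\sigma_j}\chi_A$.
\end{prop}
\begin{proof}
Suppose first that $A$ is relatively compact in $\R^2\setminus\{0\}$. Choose test functions $0\leq f_l\leq1$, supported in a common compact subset of $\R^2\setminus\{0\}$, that converge to $\chi_A$ in $L^1$. By \eqref{e:SV}, $\widehat{f_l}\to N_A$ in $L^1(\mu)$. By \eqref{e:Lq} these functions are dominated by a fixed function in $L^2(\mu)$, so they converge in $L^2(\mu)$ too. Also $M_\sigma f_l\to M_\sigma\chi_A$ in $L^2(\R/\pi\Z)$, and hence in $\cV_\sigma$. All the claims now follow from Propositions \ref{p:temp} and \ref{p:exc}, Lemma \ref{l:mellin}, and the identity $M_\sigma\chi_{RA}=R^{1+\sigma}M_\sigma\chi_A$.

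In general, let $A_l=A\cap\{1/l<|v|<l\}$. The functions $N_{A_l}$ increase to $N_A$, and by the first case they are bounded in $L^2(\mu)$. So they converge to $N_A$ in $L^2(\mu)$, and we may pass to the limit.
\end{proof}

For $0<\eps<1$ we define the remainder
\begin{equation}\label{e:E}
E_\eps(A)=N_A-c|A|-\sum_{\sigma_j\geq\eps}P_jN_A.
\end{equation}
It is additive over disjoint unions. Proposition \ref{p:sets} and the convergence of $\sum_j|b_j|^2$ give
\begin{equation}\label{e:Ebound}
\|E_\eps(A)\|_2^2\ll|A|+|A|^{1+\eps}.
\end{equation}

\section{Integrability of the exceptional terms}
In this section we prove the counterpart of the $L^p$ bound for residual forms used in \cite{Kel17}. The following observation takes the place of the Fourier expansion.

\begin{lem}\label{l:split}
Let $j\geq1$ and $0<\eps\leq\sigma_j$. Then $\vf_j=\rho+\psi$, where $\rho$ is a bounded spherical function and $\psi\in\cR_\eps$.
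\end{lem}
\begin{proof}
Let $Y$ be the span of the constants and of the $\vf_l$ with $\sigma_l\geq\eps$. Bounded spherical functions are dense among spherical functions in $L^2(\mu)$, so their orthogonal projections form a dense subspace of $Y$. As $Y$ is finite dimensional, this subspace is all of $Y$. Choose a bounded spherical $\rho$ that projects to $\vf_j$.
\end{proof}

\subsection{Eigenfunctions}
\begin{prop}\label{p:Lp}
We have $\vf_j\in L^p(\mu)$ for all $1\leq p<2/(1-\sigma_j)$.
\end{prop}
\begin{proof}
Write $\sigma=\sigma_j$, and decompose $\vf_j$ as in Lemma \ref{l:split}. For $r\geq1$ we have
$$\vf_j=\Phi_\sigma(r)^{-1}\cA_r\rho+\Phi_\sigma(r)^{-1}\cA_r\psi.$$
The first term is bounded by $Cr^{1-\sigma}$ for some $C=C(j,\eps)$. By \eqref{e:Ar} the second has $L^2$ norm $O_{j,\eps}(r^{\eps-\sigma})$. Chebyshev's inequality gives
$$\mu\{|\vf_j|>2Cr^{1-\sigma}\}\ll_{j,\eps}r^{-2+2\eps}.$$
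Hence $\vf_j\in L^p(\mu)$ for $p<(2-2\eps)/(1-\sigma)$, and $\eps$ can be taken arbitrarily small.
\end{proof}

\subsection{Counting functions}
The function $P_jN_A$ need not be $K$-finite, so Proposition \ref{p:Lp} does not apply to it. We first approximate it by an average of translates of $\vf_j$. This is a spectral version, valid for any set, of the comparison between counting functions and circle averages in \cite{EM01}.

\begin{lem}\label{l:average}
Let $j\geq1$ and let $A$ be a bounded Borel subset of $\{|v|>1\}$. Then
$$\Big\|P_jN_A-\frac{b_j}{\kappa_{\sigma_j}}\int_Ag_v\cdot\vf_j\,dv\Big\|_2^2\ll_j|A|.$$
\end{lem}
\begin{proof}
Write $\sigma=\sigma_j$ and work in $\cV_\sigma$. For $v=re_\theta$, the $n$th Fourier coefficient of $g_v\cdot h^\circ$ is $p_n(r)e^{-2in\theta}$. Put
$$f_n(r)=\int_0^{2\pi}\chi_A(re_\theta)e^{-2in\theta}d\theta,\qquad d_n(r)=\frac{r^{\sigma-1}}\pi-\frac{p_n(r)}{\kappa_\sigma}.$$
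By Proposition \ref{p:sets}, \eqref{e:norm} and \eqref{e:Mn}, the left hand side equals
$$|b_j|^2\sum_n\omega_n\Big|\int_1^\infty f_n(r)d_n(r)\,r\,dr\Big|^2.$$
With $L=1+|n|$, Lemma \ref{l:pn} gives
$$\int_1^\infty|d_n(r)|^2r\,dr\ll_\sigma\int_1^{\sqrt L}r^{2\sigma-1}dr+L^{2\sigma}\int_{\sqrt L}^\infty r^{-2\sigma-1}dr\ll_\sigma L^\sigma.$$
Since $\omega_n\ll_\sigma L^{-\sigma}$, the inequalities of Cauchy--Schwarz and Bessel bound the sum by a constant times
\[
\sum_n\int_1^\infty|f_n(r)|^2r\,dr\leq2\pi|A|.\qedhere
\]
\end{proof}

\begin{prop}\label{p:LpA}
Let $j\geq1$ and $1\leq p<2/(1-\sigma_j)$. For every Borel set $A$ of finite area,
$$\|P_jN_A\|_p\ll_{j,p}|A|^{\frac{1+\sigma_j}2}.$$
\end{prop}
\begin{proof}
Write $\sigma=\sigma_j$, and choose $0<\eps\leq\sigma$ with $p<(2-2\eps)/(1-\sigma)$. Constants in this proof may depend on $j$ and $p$. By the approximation in the proof of Proposition \ref{p:sets} and Fatou's lemma, we may assume that $A$ is bounded. We may also assume that $|A|>0$. By \eqref{e:Pj}, the function
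$$Z=|A|^{-\frac{1+\sigma}2}P_jN_A$$
does not change when $A$ is dilated.

Given $V\geq1$, dilate $A$ so that $|A|=V$, and let $A'=A\setminus D_1$. Write $\vf_j=\rho+\psi$ as in Lemma \ref{l:split}. Applying Lemma \ref{l:average} to $A'$ and \eqref{e:Pj} to $A\cap D_1$, we obtain
$$V^{\frac{1+\sigma}2}Z=\frac{b_j}{\kappa_\sigma}\int_{A'}g_v\cdot\rho\,dv+\frac{b_j}{\kappa_\sigma}\int_{A'}g_v\cdot\psi\,dv+Q,\qquad\|Q\|_2^2\ll V.$$
The first term is bounded by $CV$ almost everywhere, with $C$ independent of $A$ and $V$. For the second, \eqref{e:decay}, \eqref{e:det} and Lemma \ref{l:mellin} give
\begin{align*}
\Big\|\int_{A'}g_v\cdot\psi\,dv\Big\|_2^2&\ll\int_{A'}\int_{A'}\|g_w^{-1}g_v\|^{\eps-1}\,dv\,dw\\
&\leq\int_A\int_A|\det(w,v)|^{\eps-1}\,dv\,dw\ll V^{1+\eps}.
\end{align*}
By Chebyshev's inequality,
$$\mu\big\{|Z|>2CV^{\frac{1-\sigma}2}\big\}\ll V^{\eps-1}.$$
This holds for every $V\geq1$ with the same function $Z$. Hence
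$$\mu\{|Z|>\lambda\}\ll\lambda^{-(2-2\eps)/(1-\sigma)}\qquad(\lambda\geq2C),$$
and so $\|Z\|_p\ll1$.
\end{proof}

\section{Application to counting}

\subsection{From variance to almost sure bounds}
We use the standard dyadic argument of Rademacher and Menshov, as in \cite{Sch60}.

\begin{lem}\label{l:dyadic}
Let $\alpha\geq1$, and let $S_0=0,S_1,S_2,\ldots\in L^2(\mu)$ satisfy $\|S_n-S_m\|_2^2\ll(n-m)^\alpha$ for all $m<n$. Then for a.e.\ $x$ we have $S_n(x)=O(n^{\alpha/2}\log^2n)$ as $n\to\infty$.
\end{lem}
\begin{proof}
For $n\leq2^k$, the interval $(0,n]$ is a disjoint union of at most $k+1$ dyadic intervals. By Cauchy--Schwarz,
$$\int\max_{n\leq2^k}|S_n|^2d\mu\ll(k+1)\sum_{l=0}^k2^{k-l}2^{l\alpha}\ll k^22^{k\alpha}.$$
The maximum of $|S_n|$ therefore exceeds $k^22^{k\alpha/2}$ on a set of measure $O(k^{-2})$. Almost every $x$ lies in only finitely many of these sets.
\end{proof}

\subsection{Proof of main theorems}
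\begin{proof}[Proof of Theorem \ref{t:var}]
The decomposition in Proposition \ref{p:sets} is orthogonal. The result follows because $|A|^{1+\sigma_j}\leq|A|+|A|^{1+\sigma_1}$ and $\sum_j|b_j|^2<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:BC}]
We start with the asymptotic formula, and first insert sets of integer area into the family. For $n\in\N$ let $A_n^-$ be the union of the $A_t$ of area at most $n$, and let $A_n^+$ be the intersection of the remaining $A_t$. Since the family is increasing, both can be taken over countably many $t$. So they are Borel sets, with $A_n^-\subseteq A_n^+$ and $|A_n^-|\leq n\leq|A_n^+|$.

Let $C_0=\emptyset$ and $C_n=A_n^-\cup(A_n^+\cap D_r)$, where $r\in[0,\infty]$ is the least radius for which $|C_n|=n$. The sets $C_n$ increase, and
$$C_n\subseteq A_t\subseteq C_{n+1}\qquad\text{whenever }n<|A_t|\leq n+1.$$
Theorem \ref{t:var}, applied to $C_n\setminus C_m$, shows that $S_n=N_{C_n}-cn$ satisfies the hypothesis of Lemma \ref{l:dyadic} with $\alpha=1+\sigma_1$. This gives the formula for the sets $C_n$, and the inclusions give it for the sets $A_t$.

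If $|A|=\infty$, the formula with $A_t=A\cap D_t$ shows that $\Lambda_x\cap A$ is infinite for a.e.\ $x$. If $|A|<\infty$, then $N_A$ is integrable by \eqref{e:SV}, and hence finite a.e.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mink}]
We may assume that $\eps<1$. Let $J$ be the number of $j$ with $\sigma_j\geq\eps$. If $|N_A(x)-c|A||\geq\delta|A|$, then by \eqref{e:E} one of the functions $E_\eps(A),P_1N_A,\ldots,P_JN_A$ has size at least $\delta|A|/(J+1)$ at $x$.

For $E_\eps(A)$, this happens with probability $O_{\eps,\delta}(|A|^{\eps-1})$ by \eqref{e:Ebound}. For $P_jN_A$ we apply Markov's inequality with the exponent $p=(2-2\eps)/(1-\sigma_j)\geq2$. By Proposition \ref{p:LpA} the probability is
$$\ll_{\eps,\delta}|A|^{-p}\,\|P_jN_A\|_p^p\ll_\eps|A|^{-p(1-\sigma_j)/2}=|A|^{\eps-1}.$$
This proves the first statement. The second is the case $\delta=c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dilate}]
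We may assume that $|\Omega|=1$ and $\eps<1$. Put $\psi_j=P_jN_\Omega$. By \eqref{e:Pj} and \eqref{e:E}, for every $n\in\N$ and $R=\sqrt n$ we have, almost everywhere,
$$N_{R\Omega}=cR^2+\sum_{\sigma_j\geq\eps/2}\psi_jR^{1+\sigma_j}+E_{\eps/2}(R\Omega).$$
The sets $\sqrt n\,\Omega$ increase and have area $n$. By \eqref{e:Ebound}, Lemma \ref{l:dyadic} applies to $S_n=E_{\eps/2}(\sqrt n\,\Omega)$ with $\alpha=1+\eps/2$. So for a.e.\ $x$ the last term is $o(R^{1+\eps})$. The same is true of the finitely many terms with $\eps/2\leq\sigma_j<\eps$.

Finally, $N_{R\Omega}(x)$ is increasing in $R$, and the main terms vary by $O_x(1)$ as $R$ runs over $[\sqrt n,\sqrt{n+1}]$. The expansion therefore holds for all large $R$.
\end{proof}

\section{Shrinking targets for the horocycle flow}
With Proposition \ref{p:Lp} in hand, we follow the proof given in \cite{Kel17} for hyperbolic surfaces.

\begin{proof}[Proof of Theorem \ref{t:horo}]
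Let $\beta_m\psi(x)=\frac1m\sum_{k=1}^m\psi(u_kx)$. Expanding the square gives
$$\|\beta_m\psi\|_2^2\leq\frac1m\sum_{|k|<m}|\langle u_k\cdot\psi,\psi\rangle|.$$
Fix $0<\eps<1$. Since $\|u_k\|\asymp1+|k|$, it follows from \eqref{e:decay} that
$$\|\beta_m\psi\|_2^2\ll_\eps m^{\eps-1}\|\psi\|_2^2\quad(\psi\in\cR_\eps),\qquad\|\beta_m\vf_j\|_2^2\ll_jm^{\sigma_j-1}.$$

Let $B$ be a spherical set of positive measure, and write
$$\chi_B=\mu(B)+\sum_{\sigma_j\geq\eps}\langle\chi_B,\vf_j\rangle\vf_j+\psi,\qquad\psi\in\cR_\eps.$$
By Proposition \ref{p:Lp} and H\"older's inequality, $|\langle\chi_B,\vf_j\rangle|^2\ll_{j,\eps}\mu(B)^{1+\sigma_j-\eps}$. Hence
\begin{equation}\label{e:MET}
\Big\|\frac{\beta_m\chi_B}{\mu(B)}-1\Big\|_2^2\ll_\eps\frac{m^\eps}{m\mu(B)}+\sum_{\sigma_j\geq\eps}\frac{\mu(B)^{-\eps}}{(m\mu(B))^{1-\sigma_j}}.
\end{equation}
Take $\eps=\frac12(1-\eta)(1-\sigma_1)$. When $\mu(B)\asymp m^{-\eta}$, the right hand side is $O(m^{-\eps})$.

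Apply \eqref{e:MET} to the pairs $(m,B)=(2^l,B_{2^{l+1}})$ and $(m,B)=(2^{l+1},B_{2^l})$. The bounds are summable in $l$, so along both sequences $\beta_m\chi_B(x)/\mu(B)\to1$ for a.e.\ $x$. For $2^l\leq m\leq2^{l+1}$, since the targets are nested,
$$2^l\beta_{2^l}\chi_{B_{2^{l+1}}}(x)\leq\#\{1\leq k\leq m:u_kx\in B_m\}\leq2^{l+1}\beta_{2^{l+1}}\chi_{B_{2^l}}(x).$$
For a.e.\ $x$ and all large $l$, both outer terms are $\asymp m^{1-\eta}$.
\end{proof}

\end{document}
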